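\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amssymb,mathtools}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\TT}{\mathbb T}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\polylog}{polylog}

\begin{document}

\title[Sampling spanning trees in nearly linear work]{Sampling Spanning Trees in Nearly Linear Work and Polylogarithmic Depth}
\author{Claude}
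\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a random spanning tree of a weighted graph with $m$ edges can be sampled, within total variation distance $\varepsilon$, in $m\polylog(m/\varepsilon)$ work and $\polylog(m/\varepsilon)$ depth. The algorithm draws a random phase on each edge and solves a nonlinear perturbation of the Laplace equation by corrections that reuse these draws. The determinant in the matrix-tree theorem appears as the Jacobian of this equation, so no marginal probability has to be computed. The same scheme gives nearly linear sequential time for directed Eulerian tours and for weighted arborescences of Eulerian digraphs. For arborescences of general digraphs, the dependence on the hitting time of the root is polylogarithmic.
\end{abstract}

\maketitle

\section{Introduction}

Random spanning trees can be generated by random walks \cite{Aldous,Broder,Wilson} or by evaluating determinants \cite{CMN}. Faster algorithms based on Laplacian solvers \cite{KM,DKPRS} led to the $m^{1+o(1)}$ bound of Schild \cite{Schild} for graphs with $m$ edges. Anari, Liu, Oveis Gharan, Vinzant and Vuong \cite{ALOVV} reached nearly linear time with a Markov chain that exchanges one edge at each step.

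Polylogarithmic parallel time was obtained by Teng \cite{Teng} for unweighted graphs and by Anari, Hu, Saberi and Schild \cite{AHSS} for weighted graphs. General reductions from sampling to counting \cite{AHLVXY,ACV} give another route, and distributed versions are studied in \cite{DNPT,AH}. To our knowledge, no sampler of polylogarithmic depth has nearly linear work, although Laplacian systems can be solved within both bounds \cite{PS,SZ}. The reductions to counting need all edge marginals to inverse-polynomial accuracy, whereas the standard estimator uses about $\delta^{-2}$ Laplacian solves for accuracy $\delta$ \cite{SS}.

For directed graphs, a nearly linear bound has been missing even in the sequential model. Arborescences can be sampled in matrix-multiplication time \cite{CMN}, or in a time governed by hitting times of the random walk \cite{Wilson}. On unweighted Eulerian digraphs with $n$ vertices, random walks give uniform arborescences and Eulerian tours in time $O(mn)$ \cite{KMUW,Wilson}. The best bound for tours that we know is $m^{3/2}\polylog m$, due to Anari \cite{Anari}.

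Our starting point is Bui's analysis \cite{Bui} of the Parareal method \cite{LMT} for stochastic boosting. There, a random fine map is approximated through a deterministic coarse map built from its mean field, and all corrections use the same draws. Each correction then gains one power of the noise scale. We apply this principle to a stationary equation instead of a time evolution. Two further ideas have earlier sources. Revealing a sample through a sequence of noisy observations is the method of localization \cite{Eldan,CE}, which was combined with Picard iteration for parallel sampling in \cite{AHLVXY,ACV}. Cancelling a determinant against the Jacobian of a change of variables goes back to Nicolai \cite{Nicolai}; a related interpretation of the matrix-tree theorem as the volume of a torus is given in \cite{ABKS}.

The new ingredient is a periodic choice of the fine map. For uniform random phases, its zero gives \emph{exactly} a noisy observation of a random spanning tree, and each correction costs one Laplacian solve. In total, $O(\log^2(m/\varepsilon))$ solves produce a tree with error $\varepsilon$. This yields nearly linear work and polylogarithmic depth for arbitrary positive weights (Theorem~\ref{thm:trees}). We then obtain nearly linear sequential time for directed Eulerian tours (Theorem~\ref{thm:tours}). The same holds for weighted arborescences, up to a factor polylogarithmic in the weight ratio and the hitting time of the root (Theorem~\ref{thm:arb}).

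Section~\ref{sec:setting} defines the correction scheme. Section~\ref{sec:bounds} bounds its error and treats undirected graphs. Section~\ref{sec:tours} is devoted to Eulerian tours and Section~\ref{sec:arb} to arborescences.

\section{Determinantal measures and the correction scheme}\label{sec:setting}

Fix $0<\varepsilon\le1/2$ and a finite set $E$ with at most $m$ elements, where $m\ge2$. To sample a law \emph{with error $\varepsilon$} means to produce an output whose law is within total variation distance $\varepsilon$ of it. Work and depth count arithmetic operations, as in the solver results quoted below. Vector norms are Euclidean unless indicated, and matrix norms are operator norms. Scalar functions and products of vectors act coordinatewise.

Let $\mu$ be a probability measure on the subsets of $E$. For $\lambda\in(0,\infty)^E$, define its tilt by
\[
\mu_\lambda(S)\propto\mu(S)\prod_{e\in S}\lambda_e .
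\]
We say that $\mu$ has \emph{contractive kernels} if, for every $\lambda$, there is a real matrix $K_\lambda$ such that
\begin{equation}\label{eq:kernel}
\|K_\lambda\|\le1,\qquad
\sum_{S\subseteq E}\mu_\lambda(S)\prod_{e\in S}(1+z_e)=\det\bigl(I+K_\lambda\diag(z)\bigr),\quad z\in\R^E .
\end{equation}
The matrix $K_\lambda$ need not be symmetric.

Let $\TT=\R/2\pi\mathbb Z$, with its uniform probability measure, and fix the noise scale $s=1/2$. For a tilt $\lambda$ and a draw $\xi\in\TT^E$, define the fine and coarse maps on $\R^E$ by
\[
\cF_\xi(y)=y+sK_\lambda\sin(\xi+y),\qquad \cG(y)=y .
\]
If $\xi$ is uniform, then $\E\cF_\xi(y)=\cG(y)$. We approximate the zero of $\cF_\xi$ by starting from the zero of $\cG$ and solving $\cG(y^{(k+1)})=\cG(y^{(k)})-\cF_\xi(y^{(k)})$. Explicitly,
\begin{equation}\label{eq:correction}
y^{(0)}=0,\qquad y^{(k+1)}=-sK_\lambda\sin(\xi+y^{(k)}),\qquad 0\le k<J .
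\end{equation}
All $J$ corrections use the same $\xi$.

The sampler has $R$ stages and starts from $\lambda^0=\one$. Stage $j$ draws a new uniform $\xi^j$, runs \eqref{eq:correction} with $\xi=\xi^j$ and $\lambda=\lambda^{j-1}$, and sets
\begin{equation}\label{eq:update}
c^j=\cos(\xi^j+y^{(J)}),\qquad \lambda^j=\lambda^{j-1}(1+sc^j).
\end{equation}
The output is
\begin{equation}\label{eq:output}
\widehat S=\Bigl\{e\in E:\ \frac1R\sum_{j=1}^Rc^j_e>\frac18\Bigr\}.
\end{equation}
Every tilt that occurs lies in $[2^{-R},2^R]^E$.

\medskip
\noindent\textbf{Example. Spanning trees.} Let $E$ be the edge set of a connected graph with weights $w_e>0$. Let $\mu$ give each spanning tree a probability proportional to the product of its weights. Write $B$ for the signed edge--vertex incidence matrix, and put
\begin{equation}\label{eq:transfer}
W=\diag(w\lambda),\qquad L=B^\top WB,\qquad K_\lambda=W^{1/2}BL^+B^\top W^{1/2},
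\end{equation}
where $L^+$ is the pseudoinverse. This is the transfer-current kernel \cite{BP}. It is an orthogonal projection, and it is unchanged if $B$ is replaced by the matrix $B_0$ obtained by deleting one column. With $Z=\diag(z)$, Sylvester's determinant identity gives
\[
\det(I+K_\lambda Z)=\frac{\det\bigl(B_0^\top W(I+Z)B_0\bigr)}{\det(B_0^\top WB_0)} .
\]
The matrix-tree theorem now proves \eqref{eq:kernel}. In terms of vertex potentials, with $y=W^{1/2}B\phi$, a correction is the Laplacian system
\[
L\phi^{(k+1)}=-sB^\top W^{1/2}\sin\bigl(\xi+W^{1/2}B\phi^{(k)}\bigr).
\]

\section{Error bounds}\label{sec:bounds}

Throughout this section, $\mu$ has contractive kernels. We begin with an exact identity: a stage in which the fine equation is solved without error amounts to observing a sample of $\mu_\lambda$ through independent noise.

\begin{proposition}\label{prop:exact}
Fix $\lambda$ and put $\Phi(x)=x+sK_\lambda\sin x$. Then $\Phi$ induces a diffeomorphism of $\TT^E$. For every $\xi$, the map $\cF_\xi$ has a unique zero $y^*$, and $\xi+y^*=\Phi^{-1}(\xi)$ in $\TT^E$.

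Let $S$ have law $\mu_\lambda$. Given $S$, let $X\in\TT^E$ have independent coordinates, with density $1+s\cos x_e$ for $e\in S$ and density $1$ for $e\notin S$. Then $\Phi(X)$ is uniform on $\TT^E$, and the conditional law of $S$ given $\Phi(X)$ is $\mu_{\lambda(1+s\cos X)}$.
\end{proposition}

\begin{proof}
For $\xi\in\R^E$, the map $x\mapsto\xi-sK_\lambda\sin x$ is $s$-Lipschitz and so has a unique fixed point. Thus $\Phi$ is a bijection of $\R^E$. It commutes with translations by $2\pi\mathbb Z^E$ and therefore induces a bijection of $\TT^E$. Its derivative
\[
D\Phi(x)=I+sK_\lambda\diag(\cos x)
\]
is invertible, so this bijection is a diffeomorphism. The assertion about $y^*$ follows from $\cF_\xi(y)=\Phi(\xi+y)-\xi$.

The pair $(S,X)$ has joint density $\mu_\lambda(S)\prod_{e\in S}(1+s\cos x_e)$. By \eqref{eq:kernel}, the density of $X$ is
\[
\sum_S\mu_\lambda(S)\prod_{e\in S}(1+s\cos x_e)=\det D\Phi(x).
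\]
The change-of-variables formula shows that $\Phi(X)$ is uniform. Conditioning on $\Phi(X)$ is the same as conditioning on $X$, and Bayes' formula gives the last assertion.
\end{proof}

\subsection{General error bounds}

We allow inexact kernel products and rounding.

\begin{assumption}\label{ass:product}
For $\lambda\in[2^{-R},2^R]^E$ and $v\in[-1,1]^E$, the product $K_\lambda v$ is computed by a routine that uses fresh randomness. With probability at least $1-\delta$, the routine \emph{succeeds}, meaning that its error has norm at most $\delta$. Each computed vector of sines or cosines lies in $[-1,1]^E$ and is within distance $\delta$ of its exact value.
\end{assumption}

The last condition requires only $O(\log(m/\delta))$ bits of each coordinate of $\xi$. The next lemma is the counterpart of \cite[Theorem~3.4]{Bui} for our equation.

\begin{lemma}\label{lem:correction}
Under Assumption~\ref{ass:product}, suppose that all products in a stage succeed. Then
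\[
\|y^{(k)}-y^*\|\le s^{k+1}\sqrt m+2\delta,\qquad 0\le k\le J .
\]
If $J\ge\log_2(\sqrt m/\delta)$, the vector $c$ computed in this stage satisfies $\|c-\cos(\xi+y^*)\|\le4\delta$.
\end{lemma}

\begin{proof}
We have $y^*=-sK_\lambda\sin(\xi+y^*)$, so $\|y^*\|\le s\sqrt m$. The numerical error in one correction is at most $2s\delta=\delta$. Since the same $\xi$ occurs in both equations, subtraction gives
\[
\|y^{(k+1)}-y^*\|\le s\|y^{(k)}-y^*\|+\delta .
\]
Induction proves the first bound. For the stated $J$, it is at most $3\delta$ at $k=J$, and evaluating the cosines adds at most $\delta$.
\end{proof}

The stages are combined by a coupling, so that their errors add and are not amplified.

\begin{theorem}\label{thm:general}
There is an absolute constant $C$ with the following property. Set
\[
R=\lceil200\log(4m/\varepsilon)\rceil,\qquad \delta=(\varepsilon/m)^C,\qquad J=\lceil\log_2(\sqrt m/\delta)\rceil .
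\]
Under Assumption~\ref{ass:product}, the output \eqref{eq:output} samples $\mu$ with error $\varepsilon$. The algorithm uses $RJ=O(\log^2(m/\varepsilon))$ kernel products. Its other operations take $m\polylog(m/\varepsilon)$ work and $\polylog(m/\varepsilon)$ depth.
\end{theorem}

\begin{proof}
Choose $C$ so that
\begin{equation}\label{eq:delta}
R(J+8\sqrt m)\delta\le\varepsilon/2 .
\end{equation}
In particular, $4\delta\le1/40$. Let $S_0$ have law $\mu$. Independently, take independent angles $A^{j,0}_e$ and $A^{j,1}_e$, for $e\in E$ and $1\le j\le R$, with densities $1$ and $1+s\cos x$, respectively.

We construct a run of the algorithm together with sets $S_1,\ldots,S_R$. Let $\cH_j$ be generated by the draws and the internal randomness of the first $j$ stages. We maintain that the conditional law of $S_j$ given $\cH_j$ is $\mu_{\lambda^j}$.

At stage $j$, set $X^j_e=A^{j,1}_e$ for $e\in S_{j-1}$, and $X^j_e=A^{j,0}_e$ otherwise. Put $\xi^j=\Phi(X^j)$, where $\Phi$ is formed with $\lambda^{j-1}$. The angles of stage $j$ are independent of $\cH_{j-1}$ and $S_{j-1}$. By Proposition~\ref{prop:exact}, $\xi^j$ is uniform conditionally on $\cH_{j-1}$, as the algorithm requires. Run the stage with this draw and independent internal randomness. The same proposition shows that, given $\cH_j$, the set $S_{j-1}$ has law $\mu_{\lambda'}$, where
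\[
\lambda'=\lambda^{j-1}(1+s\cos X^j).
\]
Using fresh randomness, obtain $S_j$ from $S_{j-1}$ by a maximal coupling of $\mu_{\lambda'}$ and $\mu_{\lambda^j}$.

Suppose that the products of stage $j$ succeed. Lemma~\ref{lem:correction} gives $\|c^j-\cos X^j\|\le4\delta$. The function $a\mapsto\log(1+sa)$ is $1$-Lipschitz on $[-1,1]$, so
\[
\sum_e|\log\lambda^j_e-\log\lambda'_e|\le4\sqrt m\,\delta .
\]
Hence $\mu_{\lambda^j}\ge e^{-8\sqrt m\delta}\mu_{\lambda'}$ pointwise, and $S_j\ne S_{j-1}$ has conditional probability at most $8\sqrt m\,\delta$. By \eqref{eq:delta}, with probability at least $1-\varepsilon/2$, all products succeed and $S_0=\cdots=S_R$.

Finally, $\E\cos A^{j,0}_e=0$ and $\E\cos A^{j,1}_e=s/2=1/4$. By Hoeffding's inequality, outside an event of probability at most $2me^{-R/200}\le\varepsilon/2$,
\[
\frac1R\sum_j\cos A^{j,0}_e<\frac1{10},\qquad
\frac1R\sum_j\cos A^{j,1}_e>\frac14-\frac1{10},\qquad e\in E .
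\]
When both events hold, $|c^j_e-\cos X^j_e|\le1/40$ for all $j$ and $e$. The average in \eqref{eq:output} is then above $1/8$ for $e\in S_0$ and below $1/8$ otherwise. Thus $\widehat S=S_0$ with probability at least $1-\varepsilon$. All operations other than the products are coordinatewise, which gives the cost.
\end{proof}

Any routine with success probability $2/3$ and adjustable accuracy can be used in Assumption~\ref{ass:product}. Run it $O(\log(1/\delta))$ times in parallel with accuracy $\delta/m$, and take coordinatewise medians. We use this amplification without further comment.

\subsection{Spanning trees}

For a Laplacian $L$, write $\|\phi\|_L^2=\phi^\top L\phi$. We use the following form of the parallel solver of Sachdeva and Zhao \cite{SZ}. Given a connected graph with $m$ positively weighted edges, a vector $b\perp\one$ and $0<\eta<1/2$, it returns with probability at least $2/3$ a vector $\widetilde\phi$ such that
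\begin{equation}\label{eq:solver}
\|\widetilde\phi-L^+b\|_L\le\eta\|L^+b\|_L .
\end{equation}
It takes $m\polylog(m/\eta)$ work and $\polylog(m/\eta)$ depth.

\begin{theorem}\label{thm:trees}
For every connected graph with $m$ edges and positive weights, the weighted spanning tree law can be sampled with error $\varepsilon$ in $m\polylog(m/\varepsilon)$ work and $\polylog(m/\varepsilon)$ depth.
\end{theorem}

\begin{proof}
The kernels \eqref{eq:transfer} are contractive. Given $v\in[-1,1]^E$, apply the solver with weights $w\lambda$ and $b=B^\top W^{1/2}v$, and return $W^{1/2}B\widetilde\phi$. By \eqref{eq:solver},
\[
\|W^{1/2}B\widetilde\phi-K_\lambda v\|=\|\widetilde\phi-L^+b\|_L\le\eta\|K_\lambda v\|\le\eta\sqrt m .
\]
Multiplication by $B$ or $B^\top$ takes $O(m)$ work and $O(\log m)$ depth. Take $\eta=\delta/m^2$ and apply Theorem~\ref{thm:general}.
\end{proof}

The reduction also applies in the CONGEST model, where the random-walk algorithm of \cite{DNPT} takes $\sqrt m\,D\polylog n$ rounds on an unweighted graph of diameter $D$.

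\begin{corollary}
On a network with $n$ vertices, diameter $D$ and polynomially bounded positive integer weights, a random spanning tree can be sampled with inverse-polynomial error in $n^{o(1)}(\sqrt n+D)$ CONGEST rounds.
\end{corollary}

\begin{proof}
For polynomially bounded weight ratios and inverse-polynomial $\eta$, the solver of \cite{FGLPSY} achieves \eqref{eq:solver} in this number of rounds. The ratios remain polynomially bounded because $R=O(\log n)$. Every other step is local to an edge or a vertex.
\end{proof}

\section{Directed Eulerian tours}\label{sec:tours}

Digraphs may have loops and parallel arcs. Let $d_v$ be the total weight leaving $v$. The Laplacian $L$ is $\diag(d)$ minus the weighted adjacency matrix. An \emph{arborescence} with root $r$ selects one outgoing arc at every $v\ne r$ and contains no cycle. Its weight is the product of its arc weights. By the matrix-tree theorem, the total weight $\tau(G)$ of the arborescences is the determinant of $L$ with row and column $r$ deleted.

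The digraph is \emph{Eulerian} if the weight entering each $v$ also equals $d_v$. In that case $\tau(G)$ does not depend on $r$, it is positive exactly when $G$ is strongly connected, and
\begin{equation}\label{eq:energy}
\|\phi\|_L^2=\phi^\top L\phi=\frac12\sum_{e=(u,v)}w_e(\phi_u-\phi_v)^2 .
\end{equation}
Cohen et al.\ \cite{CKKPPRS} show that, for a strongly connected Eulerian digraph with $m$ arcs and weight ratio at most $U$, the guarantee \eqref{eq:solver} can be achieved with probability at least $2/3$ in time $m\polylog(mU/\eta)$. From now on, we bound only the sequential running time.

\subsection{Switches}

Consider a digraph made of fixed arcs and of \emph{switches}. Switch $i$ has a weight $c_i>0$, two tails $u_i,u_i'$ and two heads $v_i,v_i'$. When straight, it consists of the arcs $u_i\to v_i$ and $u_i'\to v_i'$. When crossed, it consists of $u_i\to v_i'$ and $u_i'\to v_i$.

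For numbers $p_i\in[0,1]$, let $G(p)$ contain the fixed arcs, the straight arcs with weight $(1-p_i)c_i$, and the crossed arcs with weight $p_ic_i$. We assume that $G(p)$ is Eulerian, a property that does not depend on $p$. Its Laplacian is
\[
L(p)=L(0)+\sum_ip_ic_i\,a_ib_i^\top,\qquad a_i=\one_{u_i}-\one_{u_i'},\quad b_i=\one_{v_i}-\one_{v_i'} .
\]
Each summand has rank at most one, so $\tau(G(p))$ is affine in each $p_i$. If $0<p_i<1$ and $\tau(G(p))>0$, we can therefore define a law on sets of crossed switches by
\begin{equation}\label{eq:switch-law}
\mu^p(S)=\frac{\tau(G(\one_S))}{\tau(G(p))}\prod_{i\in S}p_i\prod_{i\notin S}(1-p_i).
\end{equation}

\begin{proposition}\label{prop:switch}
The law $\mu^p$ has contractive kernels. Suppose that $G(p)$ has $m$ arcs, that the fixed weights and the $c_i$ lie in $[1,U]$, and that $1/U\le p_i\le1-1/U$. Then $\mu^p$ can be sampled with error $\varepsilon$ in time $m\polylog(mU/\varepsilon)$.
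\end{proposition}

\begin{proof}
A tilt multiplies the odds $p_i/(1-p_i)$ by $\lambda_i$. It therefore suffices to construct a kernel for each $p$. Put $L=L(p)$, $q_i=1-p_i$ and $h_i=(c_ip_iq_i)^{1/2}$. Define
\[
K_{ij}=p_i\one_{i=j}+h_ih_j\,b_i^\top L^+a_j .
\]
For $z$ near zero, let $p_i'=p_i(1+z_i)/(1+p_iz_i)$, so that $c_i(p_i'-p_i)=h_i^2z_i/(1+p_iz_i)$. Since $\tau(G(\cdot))$ is affine in each variable,
\[
\sum_S\mu^p(S)\prod_{i\in S}(1+z_i)=\frac{\tau(G(p'))}{\tau(G(p))}\prod_i(1+p_iz_i).
\]
The vectors $a_j$ and $b_i$ are orthogonal to $\one$, which spans the kernels of $L$ and $L^\top$. Hence $b_i^\top L^+a_j$ can be computed with row and column $r$ deleted. The matrix determinant lemma turns the right-hand side into
\[
\det\bigl[(1+p_iz_i)\one_{i=j}+z_ih_i^2\,b_i^\top L^+a_j\bigr]_{i,j}.
\]
After conjugation by $\diag(h)$, this is $\det(I+\diag(z)K)=\det(I+K\diag(z))$. Both sides are polynomials, so the identity in \eqref{eq:kernel} holds for all $z$.

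We next bound $\|K\|$. For a vector $\phi$, put $\alpha_i=a_i^\top\phi$ and $\beta_i=b_i^\top\phi$. Keep only the switch arcs in \eqref{eq:energy} and use $x^2+y^2\ge(x-y)^2/2$. This gives
\begin{equation}\label{eq:switch-energy}
\|\phi\|_L^2\ge\sum_iQ_i,\qquad Q_i=\frac{c_i}4\bigl\{q_i(\alpha_i-\beta_i)^2+p_i(\alpha_i+\beta_i)^2\bigr\}.
\end{equation}
Given $v$, take $\phi=L^+\sum_jh_jv_ja_j$. Then $\|\phi\|_L^2=\sum_ih_iv_i\alpha_i$ and $(Kv)_i=p_iv_i+h_i\beta_i$. Maximizing over $\alpha_i$ yields
\[
\begin{aligned}
h_iv_i\alpha_i-Q_i
&\le\frac1{c_i}\Bigl(h_iv_i+\frac{c_i}2(q_i-p_i)\beta_i\Bigr)^2-\frac{c_i}4\beta_i^2\\
&=(p_iv_i+h_i\beta_i)(q_iv_i-h_i\beta_i).
\end{aligned}
\]
Summing and using \eqref{eq:switch-energy}, we obtain $0\le\langle Kv,v-Kv\rangle$. Thus $\|Kv\|\le\|v\|$.

It remains to compute $Kv$. Minimizing $Q_i$ over either variable gives $Q_i\ge h_i^2\max(\alpha_i^2,\beta_i^2)$. By Cauchy--Schwarz, the above $\phi$ satisfies $\|\phi\|_L\le\|v\|$. Applying \eqref{eq:switch-energy} to $\widetilde\phi-\phi$ shows that a solution with guarantee \eqref{eq:solver} gives $Kv$ with error at most $\eta\|v\|$. Under the tilts used by the algorithm, the weight ratio of $G(p)$ is polynomial in $mU/\varepsilon$. The Eulerian solver and Theorem~\ref{thm:general} complete the proof.
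\end{proof}

\subsection{Tours}

In an unweighted Eulerian digraph, a \emph{transition system} is a bijection from incoming to outgoing arcs at each vertex. An Eulerian tour is a transition system that joins all arcs into one cycle. Switching networks were used to reduce vertex degrees in \cite{AHLVXY}. A random relabelling allows us to use a small network without any loss of exactness.

\begin{theorem}\label{thm:tours}
A uniform Eulerian tour of a strongly connected Eulerian digraph with $m$ arcs can be sampled with error $\varepsilon$ in time $m\polylog(m/\varepsilon)$.
\end{theorem}

\begin{proof}
If a loop is added at $v$, each tour extends in exactly $d_v$ ways. We may thus add at most $m$ loops, to be erased at the end, so that $d_v=2^{k_v}$ for every $v$.

Replace $v$ by nodes $(v,j,a)$, with level $0\le j\le k_v$ and label $a\in\{0,1\}^{k_v}$. For each $j\ge1$ and each pair of labels $a,a'$ differing only in bit $j$, insert a unit-weight switch with tails $(v,j-1,a)$, $(v,j-1,a')$ and heads $(v,j,a)$, $(v,j,a')$. Attach the outgoing arcs of $v$ to level $k_v$ by a fixed bijection. Attach its incoming arcs to level $0$ by a uniform random bijection $\sigma_v$, independently over $v$. The resulting graph $G_\sigma$ has $O(m\log m)$ arcs.

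Let $S$ be a uniform set of crossed switches, independent of $\sigma$. The pair $(\sigma,S)$ determines a transition system, which is uniform even for fixed $S$. The graph $G_\sigma(\one_S)$ is a disjoint union of cycles. Hence $\tau(G_\sigma(\one_S))$ is the indicator of the event $\mathcal T$ that the system is a tour. Conditionally on $\mathcal T$, this tour is uniform.

Given $\sigma$, the probability of $\mathcal T$ is $\tau(G_\sigma(p))$, with all $p_i=1/2$. To compute it, take a root at level $0$ and eliminate the nodes of positive level. Their block of the Laplacian is unit triangular. The Schur complement is $I-P$, where $P$ describes the walk observed at level $0$. Identify these nodes with the original arcs entering them. Each level randomizes one bit, so $P$ moves from an arc entering $v$ to a uniform arc leaving $v$. This chain is irreducible and does not depend on $\sigma$.

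It follows that $\tau(G_\sigma(p))$ is a positive constant, and $\sigma$ remains uniform given $\mathcal T$. Given $\sigma$ and $\mathcal T$, the law of $S$ is \eqref{eq:switch-law}. We therefore draw $\sigma$ uniformly and apply Proposition~\ref{prop:switch}.
\end{proof}

\section{Weighted arborescences}\label{sec:arb}

Fix a root $r$, and let $\nu_G$ be the law on arborescences proportional to their weights. Equivalently, each $v\ne r$ independently selects an outgoing arc $e$ with probability $w_e/d_v$, and we condition on the absence of cycles. Adding or deleting loops does not change the sampling problem. Neither does cutting an arc into parallel arcs with the same total weight.

A \emph{network} is a strongly connected Eulerian digraph with positive integer weights. We simplify a network by random local operations, sampled through Proposition~\ref{prop:switch}, and then lift an arborescence back.

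\subsection{Lifting arborescences}

\begin{lemma}\label{lem:contract}
In an Eulerian digraph, suppose that $v\ne r$ has exactly one incoming arc $e=(u,v)$, with $u\ne v$. Form $G/e$ by deleting $e$ and $v$ and giving the outgoing arcs of $v$ the tail $u$. Then $\tau(G)=w_e\tau(G/e)$. If this is positive, a sample of either of $\nu_G$ and $\nu_{G/e}$ can be converted locally into a sample of the other.
\end{lemma}

\begin{proof}
Selecting $e$ at $u$ and $f$ at $v$ corresponds to selecting $f$ at $u$ in $G/e$, and the weights differ by the factor $w_e$. If $e$ is not selected, then $v$ is a leaf and its selection is unconstrained. The possible selections have total weight $d_v=w_e$. In this case we forget the selection at $v$, or draw it in proportion to weight, according to the direction of conversion.
\end{proof}

The second lemma permits dependent selections. The count in its proof is a form of Cayley's formula for rooted forests.

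\begin{lemma}\label{lem:merge}
Let each vertex other than $r$ select a random exit, where every exit has a fixed head. Suppose that $v_1,\ldots,v_d$ select from a common list. Assume that their selections are exchangeable, have marginal law $\pi$, and are independent of all other selections. In the \emph{merged} experiment, these vertices are identified to one vertex $v$, which selects according to $\pi$.

Given an acyclic outcome of the first experiment, keep the other selections and give $v$ the exit of the last $v_i$ on the path from $v_1$ to $r$. This map carries the probability measure restricted to acyclic outcomes to the corresponding restriction in the merged experiment.
\end{lemma}

\begin{proof}
Fix the other selections. We may assume that they contain no cycle. The \emph{type} of an exit is the first vertex of $\{r,v_1,\ldots,v_d\}$ reached from its head. The merged outcome is acyclic exactly when $v$ takes an exit of type $r$.

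Condition also on the multiset of exits selected by $v_1,\ldots,v_d$. Regard its elements as $d$ distinct tokens, assigned uniformly to these vertices. We claim that, if $k$ tokens have type $r$, the outcome is acyclic with probability $k/d$. This is clear for $d=1$. For $d\ge2$, let $j$ tokens have type $v_d$, and expose the token assigned to $v_d$. If it has type $v_d$, there is a cycle. Otherwise we remove $v_d$, and those $j$ tokens inherit the exposed type. By induction, the probability is
\[
\frac kd\cdot\frac{k-1+j}{d-1}+\frac{d-k-j}d\cdot\frac k{d-1}=\frac kd .
\]
The map always returns a token of type $r$, and permuting these tokens preserves acyclicity and the last $v_i$ on the path. Each is therefore returned with probability $1/d$. An exit $f$ has expected multiplicity $d\pi(f)$ among the tokens. Hence each exit $f$ of type $r$ is returned with probability $\pi(f)$, as required.
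\end{proof}

With dynamic trees \cite{ST}, this map takes $O(d\log m)$ time on a tree of size $O(m)$. We find the highest $v_i$ among the ancestors of $v_1$, including $v_1$ itself, and reattach the others to it.

\subsection{Local operations}

We use two random operations at a vertex $v\ne r$ of a network. The second is the step used for vertex elimination in \cite{CKKPPRS}.

\emph{Halving.} Suppose that the incoming arcs are divided into two groups of weight $d_v/2$, and likewise the outgoing arcs. Replace $v$ by vertices $v_1,v_2$ that receive the two incoming groups. A fair coin assigns one outgoing group to each.

\emph{Splitting off.} Suppose that $v$ has no loop and at least three incident arcs. Fix a lightest incident arc, of weight $c$; then $c<d_v$. Choose a partner among the arcs on the other side of $v$, with probability proportional to weight. If the two arcs are $u\to v$ and $v\to x$, lower both weights by $c$, delete arcs of weight zero, and add an arc $u\to x$ of weight $c$. The number of arcs at $v$ decreases, and the total number of arcs does not increase.

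A \emph{round} applies halving at a set of non-root vertices, or splitting off at an independent set of non-root vertices. Let $\omega$ collect the coins or partners, let $\pi(\omega)$ be their product law, and let $G_\omega$ be the resulting Eulerian digraph.

\begin{proposition}\label{prop:round}
Let $G$ be a network with $m$ arcs and $\max_vd_v\le U$. The law proportional to $\pi(\omega)\tau(G_\omega)$ is well defined and can be sampled with error $\varepsilon$ in time $m\polylog(mU/\varepsilon)$. If $\omega$ has this law and $T$ has conditional law $\nu_{G_\omega}$, then $(\omega,T)$ can be converted into a sample of $\nu_G$ in time $O(m\log m)$.
\end{proposition}

\begin{proof}
We first define an auxiliary graph $G'_\omega$, in which each treated vertex $v$ is replaced by a group with exchangeable selections. The selections are those obtained by drawing $\omega$ from $\pi$ and then choosing arcs independently in proportion to weight.

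For halving, the group is $v_1,v_2$. Its selections are exchangeable, with marginal law $w_f/d_v$.

For splitting off with a lightest incoming arc $e$, let $v_1$ receive $e$ and let $v_2$ receive the other incoming arcs. Give $v_1$ a copy of the partner with weight $c$, and give $v_2$ the remaining outgoing weight. The pair selects $(f,f')$ with probability
\[
\frac{w_f\,(w_{f'}-c\one_{f=f'})}{d_v(d_v-c)} .
\]
This is symmetric and has marginal law $w_f/d_v$.

For splitting off with a lightest outgoing arc $f$, give every incoming arc $e$ its own head $v_e$. Give all outgoing arcs except $f$ to a further vertex $v'$. Each $v_e$ sends its weight $w_e$ to $v'$, except that the head of the partner diverts weight $c$ to $f$. The group consists of the $v_e$. At most one of them selects $f$, and each does so with probability $(w_e/d_v)(c/w_e)=c/d_v$. Their selections are thus exchangeable.

In all cases, the vertices and total outgoing weights of $G'_\omega$ do not depend on $\omega$. Moreover, $G_\omega$ arises from $G'_\omega$ by contractions as in Lemma~\ref{lem:contract}, so $\tau(G'_\omega)$ is a constant multiple of $\tau(G_\omega)$. Lifting $T$ to $G'_\omega$ therefore gives the experiment above, conditioned to be acyclic. Before conditioning, each group selects independently of all other vertices. Apply Lemma~\ref{lem:merge} to the groups in turn, and then contract the arcs $v\to v'$ of the third case. The result has law $\nu_G$. Merging preserves the probability of being acyclic, which also proves $\sum_\omega\pi(\omega)\tau(G_\omega)>0$.

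It remains to express $\omega$ by switches. Halving uses one switch of weight $d_v/2$ with $p=1/2$. Its tails receive the incoming groups, and its heads carry the outgoing groups.

For splitting off with a lightest incoming arc $e$, let the outgoing arcs have heads $x_1,\ldots,x_k$ and weights $w_1,\ldots,w_k\ge c$. Lower each of these weights by $c$. Add nodes $t_1,\ldots,t_k$, redirect $e$ to $t_1$, and add an arc $t_k\to x_k$ of weight $c$. For $i<k$, add a switch of weight $c$ with straight arcs $t_i\to t_{i+1}$ and $v\to x_i$, and set
\[
p_i=\frac{w_i}{w_i+\cdots+w_k}.
\]
Take as partner the index $i$ of the first crossed switch, or $k$ if there is none. Under independent settings, it has law $w_i/d_v$. The path starting with $e$ ends in $x_i$, and each $x_j$ with $j\ne i$ receives a path of weight $c$ from $v$. For a lightest outgoing arc, reverse all arcs in this construction.

In every setting, each $t_i$ and each head of a halving switch has exactly one incoming arc, of fixed weight. By Lemma~\ref{lem:contract}, the value of $\tau$ is a constant multiple of $\tau(G_\omega)$. Thus \eqref{eq:switch-law} induces the required law of $\omega$. The construction has $O(m)$ arcs, and Proposition~\ref{prop:switch} applies.
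\end{proof}

\subsection{Computational cost}

Halving reduces the weights but creates vertices. Splitting off removes vertices without increasing the number of arcs. We alternate the two.

\begin{proposition}\label{prop:network}
For a network $G$ with $m$ arcs and $\max_vd_v\le U$, the law $\nu_G$ can be sampled with error $\varepsilon$ in time $m\polylog(mU/\varepsilon)$.
\end{proposition}

\begin{proof}
Put $\ell=\lceil\log_2U\rceil+1$. We perform $\ell$ phases, each with two parts, and keep the number of arcs at most $4m$. Every round is drawn as in Proposition~\ref{prop:round}.

In the first part, repeat the following step while the number $n'$ of non-root vertices exceeds $m/\ell$. Delete all loops. At least $n'/2$ non-root vertices have at most $16\ell$ incident arcs. Greedily choose an independent set of at least $n'/(32\ell+2)$ of them. Apply rounds of splitting off until each chosen vertex has just two incident arcs. This takes at most $16\ell$ rounds, during which the set remains independent and without loops. Remove its vertices by Lemma~\ref{lem:contract}. The first part ends after $O(\ell\log m)$ such steps. It increases neither the number of arcs nor any $d_v$.

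In the second part, consider every non-root vertex with $d_v>1$. Add a unit loop if $d_v$ is odd. Order its incoming arcs and mark the point at half their total weight, and do the same for its outgoing arcs. Cut all arcs at their marks into parallel arcs, and apply one round of halving. This replaces $d_v$ by $\lceil d_v/2\rceil$ and adds at most $3m/\ell$ arcs. The bound $4m$ therefore holds throughout.

After $\ell$ phases, every non-root vertex has one outgoing arc, so the arborescence is unique. Lift it through all operations in reverse order. With exact rounds, every intermediate graph is a network and the result has law $\nu_G$. There are $O(\ell^3\log m)$ rounds. Sample each with error $\varepsilon$ divided by this bound, and stop with an arbitrary output if strong connectivity is lost. The total error is at most $\varepsilon$.
\end{proof}

To remove the Eulerian hypothesis, we use the personalized PageRank algorithm of \cite{CKPPSV} with the solver of \cite{CKKPPRS}. Let $Q$ be a substochastic matrix of order at most $m$, with at most $m$ nonzero entries, each at least $1/U$. For $0<\gamma<1$, this algorithm computes $(I-\gamma Q^\top)^{-1}\one$ with $\ell^1$ error $\eta$ and probability at least $2/3$, in time $m\polylog\bigl(mU/((1-\gamma)\eta)\bigr)$.

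\begin{theorem}\label{thm:arb}
Let $G$ be a digraph with $m$ arcs and weights in $[1,U]$. Let $H$ be a given upper bound on the expected time for the weighted random walk to reach $r$, from any starting vertex. Then $\nu_G$ can be sampled with error $\varepsilon$ in time
\[
m\polylog(mUH/\varepsilon).
\]
If $G$ is Eulerian and strongly connected, the time is $m\polylog(mU/\varepsilon)$.
\end{theorem}

\begin{proof}
Let $n$ be the number of vertices, and delete the arcs leaving $r$. Let $Q$ be the transition matrix restricted to the non-root vertices. Put $1-\gamma=1/(4nH)$ and $x^*=(I-\gamma Q^\top)^{-1}\one$. The Neumann series gives $x^*\ge\one$ and $\|x^*\|_1\le nH$. Hence
\[
(I-Q^\top)x^*=\one-(1-\gamma)Q^\top x^*\ge\tfrac34\one .
\]
With failure probability at most $\varepsilon/4$, compute $x$ such that $\|x-x^*\|_1\le1/8$. Then $(I-Q^\top)x\ge\frac12\one$ and $\frac12\le x_v\le2nH$.

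Set $N=\lceil8nmU/\varepsilon\rceil$, and give each arc $e$ with tail $u$ the integer weight $\lceil Nx_uw_e/d_u\rceil$. Rescaling all arcs that leave one vertex preserves $\nu_G$. Rounding multiplies each weight by a factor between $1$ and $1+\varepsilon/(4n)$, so it changes the law by at most $\varepsilon/4$ in total variation.

At every $v\ne r$, the new outgoing weight is at least $Nx_v$. The new incoming weight is at most $N(x_v-\frac12)+m<Nx_v$. Supply the difference by an arc from $r$ to $v$. These arcs belong to no arborescence. They balance every non-root vertex, and hence also the root. We have obtained a network with $O(m)$ arcs and weights polynomial in $mUH/\varepsilon$. Apply Proposition~\ref{prop:network} with error $\varepsilon/2$.

Suppose finally that the original graph is Eulerian and strongly connected. The mean time between traversals of an arc $e=(u,v)$ is $\sum_fw_f/w_e\le mU$, and this bounds the expected time from $v$ to $u$. Summing along a directed path from $r$ shows that we may take $H=nmU$.
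\end{proof}

The hitting time in a general digraph can be exponential in $n$, and Theorem~\ref{thm:arb} does not give a nearly linear bound in that case.

\end{document}
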